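# OPTIMAL GAUSSIAN APPROXIMATION FOR FOURIER TRANSFORMS OF NONLINEAR TIME SERIES

Claude

*Autonomous unpublished manuscript*

We study how closely the Fourier transforms of a stationary causal process can be coupled with independent Brownian motions. Under geometric-moment contraction, an almost sure error of order $\log n$ is attainable if and only if a Cramér-type condition holds. This is the Komlós–Major–Tusnády rate for independent data, and it cannot be improved. No mixing, regeneration or smoothness of distributions is assumed. The approximation extends to nonstationary vector processes.

**1. Introduction.** Frequency domain inference treats the Fourier transforms of a time series as independent Gaussian variables. Shao and Wu [20] justified this for nonlinear processes. They replaced strong mixing, which can fail for the simplest recursions [1], by conditions such as geometric-moment contraction (GMC). Later work gave central limit theorems under weaker assumptions [18], laws of the iterated logarithm [7] and extreme value limits [15, 16]. Each of these results concerns a particular statistic. Behind them lies a more basic question: how far is the Fourier transform from a Gaussian process?

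For i.i.d. variables the answer at frequency zero is classical. Komlós, Major and Tusnády [14] showed that partial sums with an exponential moment can be approximated by a Brownian motion with error $O(\log n)$. The error $o(\log n)$ is impossible for non-Gaussian summands [2]. Extensions to nonidentical distributions and to vectors are due to Sakhanenko [19], Einmahl [8] and Zaitsev [23].

For nonlinear time series, Wu [21] obtained rates up to about $n^{1/4}$. Berkes, Liu and Wu [3] reached the optimal rate $o(n^{1/p})$ under $p$ moments, and Karmakar and Wu [13] treated nonstationary vectors. With exponential moments and exponentially decaying dependence, a logarithmic factor has been lost. Cuny, Dedecker, Korepanov and Merlevède [5] obtained $O(\log^2 n)$ for Hölder observables of expanding maps, and powers of $\log n$ for more general functions of i.i.d. variables are given in [6]. Merlevède and Rio [17] did obtain $O(\log n)$, for bounded functions of irreducible geometrically ergodic Markov chains. Their proof uses regeneration, which GMC does not provide. To our knowledge the rate $O(\log n)$ was not known even for a general Hölder function of the Bernoulli autoregression in [1]. We prove it for the GMC class, under a condition that is also necessary.

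Let $(\varepsilon_t)_{t\in\mathbf Z}$ be i.i.d. elements of a Polish space, let $\mathcal F_t=(\ldots,\varepsilon_{t-1},\varepsilon_t)$, and let

$$X_t=G(\mathcal F_t)\tag{1.1}$$

be real with mean zero and covariances $r(k)=\mathbf E(X_0X_k)$. The spectral density, Fourier transform and periodogram are

$$f(\lambda)=\frac1{2\pi}\sum_{k\in\mathbf Z}r(k)e^{ik\lambda},\qquad S_n(\lambda)=\sum_{t=1}^nX_te^{it\lambda},\qquad I_n(\lambda)=\frac{|S_n(\lambda)|^2}{2\pi n}.$$

We write $|\cdot|$ for Euclidean and operator norms, $\|\cdot\|$ for the $\mathcal L^2$ norm and $\#A$ for cardinality. Intervals of time are finite intervals of integers, and $\varepsilon_A=(\varepsilon_t)_{t\in A}$. The letters $c,C$ denote positive constants whose values may change. A standard complex Brownian motion has independent real and imaginary parts and $\mathbf E|W(t)|^2=t$. The probability space is enlarged when necessary.

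Section 2 states the result for Fourier transforms and two consequences for periodograms. Section 3 gives the general approximation theorem and describes the method. Examples are in Section 4, and the main proofs are in the Appendix.

**2. Fourier transforms.** Let $(\varepsilon_t')$ be an independent copy of $(\varepsilon_t)$, and let $X_n'=G(\ldots,\varepsilon_{-1}',\varepsilon_0',\varepsilon_1,\ldots,\varepsilon_n)$. We assume GMC(2): for some $\rho\in(0,1)$,

$$\|X_n-X_n'\|\le C\rho^n,\qquad n\ge0.\tag{2.1}$$

Then $r(k)=O(\rho^{|k|})$. We say that *Cramér's condition holds at $\lambda$* if, for some $c,C>0$,

$$\mathbf E\exp\{c|S_\ell(\lambda)|\}\le e^{C\ell}\qquad\text{for all }\ell\ge1.\tag{2.2}$$

For i.i.d. data this is the existence of an exponential moment. It holds for every bounded process. Given (2.2), Hölder's inequality shows that (2.1) follows from GMC($\alpha$), that is, $\mathbf E|X_n-X_n'|^\alpha\le C\rho^n$, for any $\alpha>0$.

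THEOREM 2.1. *Assume (2.1). Let $\lambda_1,\ldots,\lambda_p\in[0,\pi]$ be distinct, with $f(\lambda_j)>0$. Below, $W_1,\ldots,W_p$ are independent standard Brownian motions, with $W_j$ real if $\lambda_j\in\{0,\pi\}$ and complex otherwise. The following are equivalent.*

(i) *Condition (2.2) holds at $\lambda_1,\ldots,\lambda_p$.*

(ii) *The $W_j$ can be constructed so that, almost surely,*

$$S_n(\lambda_j)=\sqrt{2\pi f(\lambda_j)}\,W_j(n)+O(\log n),\qquad 1\le j\le p.$$

(iii) *For each $n$ the $W_j$ can be constructed so that*

$$\max_{j\le p}\max_{k\le n}\big|S_k(\lambda_j)-\sqrt{2\pi f(\lambda_j)}\,W_j(k)\big|=O_{\mathbf P}(\log n).$$

Taking $p=1$ and $\lambda_1=0$ gives the Komlós–Major–Tusnády theorem for partial sums of GMC processes, together with its converse.

REMARK 2.1. The rate is exact for every bounded process. Suppose $|X_t|\le b$, and let $\sigma^2=2\pi f(\lambda)>0$ and $\ell=\lfloor\sigma^2\log n/(4b^2)\rfloor$. Among the disjoint windows of length $\ell$ in $[1,n]$, the largest increment of $\sigma W$ has modulus at least $(1-o_{\mathbf P}(1))\sigma\sqrt{\ell\log n}$. The increments of $S_k(\lambda)$ are at most $b\ell$. So under any coupling the maximal error is at least $\{\sigma^2/(8b)-o_{\mathbf P}(1)\}\log n$.

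REMARK 2.2. An exponential moment of $X_0$ cannot replace (2.2). Let $\varepsilon_t$ be standard exponential, $Y_t=\max(Y_{t-1}-1,\varepsilon_t)$ and $X_t=Y_t-\mathbf EY_t$. Then $X_0$ has an exponential moment and (2.1) holds. Also $f(0)>0$, because the covariances are nonnegative. On the event $\varepsilon_1>\ell$, of probability $e^{-\ell}$, we have $S_\ell(0)\ge\ell^2/2-\ell\,\mathbf EY_0$. Hence (2.2) fails at $0$, and so does (iii).

In the next two corollaries we fix $\lambda\in(0,\pi)$ and assume (2.1), (2.2) and $f(\lambda)>0$. Let $I_{k,\ell}(\lambda)=|S_{k+\ell}(\lambda)-S_k(\lambda)|^2/(2\pi\ell)$ be the periodogram of the window $(k,k+\ell]$.

COROLLARY 2.1. *If $\ell/\log n\to\infty$ and $\log\ell=o(\log n)$, then*

$$\max_{0\le k\le n-\ell}\frac{I_{k,\ell}(\lambda)}{f(\lambda)\log n}\to1\qquad\text{in probability.}$$

PROOF. By Theorem 2.1, $\{I_{k,\ell}(\lambda)/f(\lambda)\}^{1/2}$ differs from $|W(k+\ell)-W(k)|/\sqrt\ell$ by $O(\log n/\sqrt\ell)=o(\sqrt{\log n})$, uniformly in $k$. The squares of the latter variables are standard exponential. A union bound gives the upper estimate, and disjoint windows give the lower one. □

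For bounded processes the conclusion fails when $\ell$ is a small multiple of $\log n$, so the lower restriction on $\ell$ is of the right order. The second corollary passes from the fixed number of ordinates in Corollary 2.1 of [20] to a band of them. Let $\theta_j=2\pi j/n$.

COROLLARY 2.2. *If $1/n\le b_n\le(\log n)^{-4}$, then for each $n$ there are i.i.d. standard exponential variables $E_j$ such that*

$$\max_{j:\,|\theta_j-\lambda|\le b_n}|I_n(\theta_j)/f(\theta_j)-E_j|=O_{\mathbf P}(\sqrt{b_n}\log^2n).$$

**3. Nonstationary vector processes.** The summands $X_te^{it\lambda}$ are neither real nor stationary, so we prove a more general statement. Let $X_t=G_t(\mathcal F_t)$, $t\in\mathbf Z$, be centered and take values in $\mathbf R^d$. Write $S_A=\sum_{t\in A}X_t$ and $S_k=S_{[1,k]}$. Let $X_{t,k}'$ be $X_t$ with $\varepsilon_s$ replaced by $\varepsilon_s'$ for all $s\le t-k$. We use three conditions.

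(A1) $\|X_t-X_{t,k}'\|\le C\rho^k$ for all $t$ and $k\ge0$, where $\rho<1$.

(A2) $\mathbf E\exp(c|S_A|)\le e^{C\#A}$ for all intervals $A$.

(A3) There are nonnegative definite matrices $\Sigma_t$ such that $\Gamma_A:=\sum_{t\in A}\Sigma_t$ satisfies $|\operatorname{cov}(S_A)-\Gamma_A|\le C$ for all intervals $A$, and $\Gamma_A\ge c\,\#A\,\mathrm{Id}$ when $\#A\ge\ell_0$.

Only the nondegeneracy in (A3) is a restriction. Under (A1), the first part holds with $\Sigma_t$ the covariance matrix of $\sum_{s\ge t}\{\mathbf E(X_s|\mathcal F_t)-\mathbf E(X_s|\mathcal F_{t-1})\}$.

THEOREM 3.1. *Assume (A1)–(A3). There is a constant $K$, depending only on $d$ and the constants in these conditions, with the following properties.*

(i) *For all $n\ge1$ and $x\ge\max(1,\log n)$ there are independent $\xi_t\sim N(0,\Sigma_t)$, $1\le t\le n$, such that*

$$\mathbf P\Big(\max_{k\le n}\Big|S_k-\sum_{t=1}^k\xi_t\Big|>Kx\Big)\le e^{-x}.\tag{3.1}$$

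*They are functions of $\varepsilon_1,\ldots,\varepsilon_n$ and of a uniform variable independent of all the innovations.*

(ii) *There is one sequence of independent $\xi_t\sim N(0,\Sigma_t)$, $t\ge1$, such that*

$$\limsup_{n\to\infty}\frac1{\log n}\Big|S_n-\sum_{t=1}^n\xi_t\Big|\le4K\qquad\text{almost surely.}$$

REMARK 3.1. The coupling in (i) depends on $x$. For independent summands one coupling serves all $x$ [14, 23]. We do not prove that refinement here.

The proof works with blocks of length $m\asymp\log n$, inside which nothing has to be coupled. The difficulties are that the block sums are dependent and that their laws may be singular. Both are removed by carrying one auxiliary vector along the sequence. We construct $V_b$ of size $O(\log n)$ and independent $Z_b$ with smooth densities such that, up to negligible errors,

$$V_{b-1}+(\text{sum over block }b)=Z_{b-1}+V_b.\tag{3.2}$$

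The vector $V_{b-1}$ contains a Gaussian component, which suppresses the high frequencies of the block sum. The vector $V_b$ recovers this component and absorbs the dependence on the next block. Thus the same noise is reused at each step, and (3.2) telescopes. The $Z_b$ are then coupled with Gaussian vectors by a dyadic scheme.

The dyadic scheme is that of [14]. Smoothing by a Gaussian component goes back to [19], and Gouëzel [9] combined added noise with factorization of characteristic functions to create independence. Our factorization comes from a polymer expansion in the sense of [10]; see [11] for a related method for $m$-dependent variables. The synchronous coupling of diffusions in Lemma A.4 is a standard device. The step (3.2) is, as far as we know, new.

**4. Applications.** Condition (2.1) is verified for many models in Section 5 of [20]. The following criterion handles (2.2).

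PROPOSITION 4.1. *Suppose $|X_t|\le C+\sum_{k\ge0}a_kg(\varepsilon_{t-k})$, where $a_k\ge0$ are summable and $g(\varepsilon_0)\ge0$ has an exponential moment. Then (2.2) holds at every frequency.*

PROOF. Let $a=\sum_ka_k$. Then $|S_\ell(\lambda)|\le C\ell+\sum_sw_sg(\varepsilon_s)$, with $0\le w_s\le a$ and $\sum_sw_s=a\ell$. Now use independence and the bound $\log\mathbf Ee^{ug(\varepsilon_0)}\le Cu$ for small $u\ge0$. □

EXAMPLE 4.1. Let $Y_t=R(Y_{t-1},\ldots,Y_{t-q};\varepsilon_t)$, where $|R(y;\varepsilon)-R(y';\varepsilon)|\le\sum_ja_j|y_j-y_j'|$ and $\sum_ja_j<1$. Suppose $R(0;\varepsilon_0)$ has an exponential moment. Theorem 5.1 of [20] gives (2.1), and iterating the recursion gives the hypothesis of Proposition 4.1. So Theorem 2.1 applies to $Y_t-\mathbf EY_t$. This covers contracting exponential autoregressions and continuous threshold autoregressions. The innovations may be discrete.

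EXAMPLE 4.2. If $Y_t$ is GMC($\alpha$) and $g$ is bounded and Hölder continuous, then $g(Y_t)-\mathbf Eg(Y_t)$ satisfies (2.1) and (2.2). The same holds for $g=\mathbf 1_{(-\infty,y]}$ if the distribution function of $Y_0$ is Hölder continuous at $y$. GARCH and bilinear processes typically have power tails, so that (2.2) fails for $Y_t$ itself, but these transforms of them are covered.

EXAMPLE 4.3. Let $Y_t=(Y_{t-1}+\varepsilon_t)/2$, with $\varepsilon_t$ uniform on $\{0,1\}$. Read backward in time, this is an orbit of the doubling map. Part (i) of Theorem 3.1 survives time reversal with $2K$ in place of $K$, and the deduction of (ii) from (i) is unchanged. Hence, for Hölder $g$ with mean zero and asymptotic variance $\sigma^2>0$, and for $U$ uniform on $[0,1]$,

$$\sum_{t=1}^ng(2^tU\bmod1)=\sigma W(n)+O(\log n)\qquad\text{almost surely.}$$

EXAMPLE 4.4. Let $A_t$ be i.i.d. invertible matrices whose law is strongly irreducible and contracting. Suppose $\log N(A_1)$ has an exponential moment, where $N(A)=\max(|A|,|A^{-1}|)$. By Le Page's theorem ([4], Chapter V), for some $\alpha>0$ the $\alpha$th moment of the projective distance between $A_n\cdots A_1u$ and $A_n\cdots A_1v$ is at most $C\rho^n$ times the $\alpha$th power of the initial distance. The stationary chain of directions $v_t$ is therefore causal and GMC [22]. For unit vectors,

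$$\big|\log|Au|\big|\le\log N(A),\qquad\big|\log|Au|-\log|Av|\big|\le N(A)^2|u-v|.$$

So $\log|A_tv_{t-1}|$, once centered, satisfies (2.1) and (2.2). Changing the initial direction alters its partial sums by an almost surely bounded amount. If $\mu$ is the top Lyapunov exponent and the asymptotic variance $\sigma^2$ is positive, then for fixed $v\ne0$,

$$\log|A_n\cdots A_1v|=n\mu+\sigma W(n)+O(\log n)\qquad\text{almost surely.}$$

## APPENDIX

Sections A.1–A.6 prove Theorem 3.1, and constants there depend only on $d$ and (A1)–(A3). A random vector having a prescribed joint law with existing variables can be realized as a function of those variables and a new independent uniform variable ([12], Theorem 6.10). We use this fact without comment. For $z\in\mathbf C^d$ we write $z\cdot y=\sum_jz_jy_j$.

**A.1. Two reductions.** By (A1) and (A3), $\Gamma_A\le C\#A\,\mathrm{Id}$. Let $m$ be an integer of order at most $x$, and let $B_b=\{(b-1)m+1,\ldots,bm\}$. To prove (3.1), it suffices to construct independent $\xi_{B_b}\sim N(0,\Gamma_{B_b})$ such that

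$$\mathbf P\Big(\max_{k\le n/m}\Big|S_{km}-\sum_{b\le k}\xi_{B_b}\Big|>Kx\Big)\le e^{-x}/2.\tag{A.1}$$

Indeed, we can then sample the $\xi_t$ conditionally on their block sums. There are at most $n\le e^x$ initial pieces $A$ of blocks. By (A2) and a Gaussian tail bound, $|S_A|+|\sum_{t\in A}\xi_t|$ exceeds a large multiple of $x$ with probability at most $e^{-2x}/2$.

We may therefore group $m_0$ consecutive observations into one, and do the same with the innovations. Fix a small absolute constant $\gamma>0$, to be chosen in Lemma A.1, and take $m_0$ with $\rho^{m_0}\le\gamma^2$. By (A1), conditioning a grouped observation on its last $k\ge1$ grouped innovations changes it by at most $C\gamma^{2k-2}$ in $\mathcal L^2$. After multiplying the process by a small constant and applying Jensen's inequality in (A2), we may assume

$$\|X_t-\mathbf E(X_t|\varepsilon_{t-k+1},\ldots,\varepsilon_t)\|\le\gamma^{2k+2}\quad(k\ge0),\qquad\mathbf Ee^{2|S_A|}\le(1+\gamma)^{\#A}.\tag{A.2}$$

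Condition (A3) persists with new constants, and

$$c_0\#A\,\mathrm{Id}\le\Gamma_A\le C_0\#A\,\mathrm{Id}\qquad(\#A\ge\ell_0).\tag{A.3}$$

**A.2. Factorization.** Let $H_A=\mathbf E(S_A|\varepsilon_A)$, with $H_\varnothing=0$. It satisfies the exponential bound in (A.2). For $I=[s,t]$ put

$$\phi_I=\mathbf E(X_t|\varepsilon_s,\ldots,\varepsilon_t)-\mathbf E(X_t|\varepsilon_{s+1},\ldots,\varepsilon_t).$$

Then $\phi_I$ is a function of $\varepsilon_I$, $\|\phi_I\|\le\gamma^{2\#I}$, and $H_A=\sum_{I\subset A}\phi_I$, the sum being over subintervals.

A *link* of an interval $J$ is a pair $\{t,t+1\}\subset J$. Cutting $J$ at a set $\mathcal C$ of links splits it into pieces. Let $H_J^{\mathcal C}$ be the sum of $H$ over these pieces. Equivalently, it is the sum of $\phi_I$ over the $I\subset J$ that contain no link of $\mathcal C$. For $z\in\mathbf C^d$ with $|z|\le1$, define

$$Q_J=\sum_{\mathcal C}(-1)^{\#\mathcal C}\exp(z\cdot H_J^{\mathcal C}).$$

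This is a function of $\varepsilon_J$. By inclusion–exclusion,

$$e^{z\cdot H_A}=\sum Q_{J_1}\cdots Q_{J_k},\tag{A.4}$$

where the sum is over all partitions of $A$ into intervals $J_1,\ldots,J_k$.

LEMMA A.1. *If $\gamma$ is small enough, then $|\mathbf EQ_J-1|\le1/100$ for $\#J=1$, and $\mathbf E|Q_J|\le100^{1-\#J}$ for $\#J\ge2$.*

PROOF. The first claim follows from (A.2). Let $q=\#J-1\ge1$. Call $I\subset J$ *bad* if $|\phi_I|>\gamma^{\#I}$, an event of probability at most $\gamma^{\#I}$. Let $\mathcal G$ be the set of links of $J$ that lie in no bad interval.

Write $\mathcal C=\mathcal C_1\cup\mathcal C_2$, with $\mathcal C_1\cap\mathcal G=\varnothing$ and $\mathcal C_2\subset\mathcal G$. For fixed $\mathcal C_1$, let $\mathcal I$ consist of the intervals that contain a link of $\mathcal G$ and no link of $\mathcal C_1$. None of them is bad, so $g_I=e^{z\cdot\phi_I}-1$ satisfies $|g_I|\le2\gamma^{\#I}$ on $\mathcal I$. We have

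$$\exp(z\cdot H_J^{\mathcal C})=\exp(z\cdot H_J^{\mathcal C_1\cup\mathcal G})\prod(1+g_I),$$

where the product is over the $I\in\mathcal I$ that contain no link of $\mathcal C_2$. Expand the product and sum over $\mathcal C_2$ with signs. Only those subfamilies of $\mathcal I$ survive that cover every link of $\mathcal G$. Such a family has total length at least $\#\mathcal G$. The signed sum of the products is therefore bounded in modulus by

$$\gamma^{\#\mathcal G/2}\prod_{I\subset J}(1+2\gamma^{\#I/2})\le\gamma^{\#\mathcal G/2}2^{\#J}.$$

Consequently $|Q_J|\le2^{\#J}\gamma^{\#\mathcal G/2}\sum_{\mathcal C}\exp|H_J^{\mathcal C}|$. The pieces of $J$ contribute independent terms to $H_J^{\mathcal C}$, so (A.2) and the Cauchy–Schwarz inequality give

$$\mathbf E|Q_J|\le8^{\#J}(\mathbf E\gamma^{\#\mathcal G})^{1/2}.$$

If $\#\mathcal G<q/2$, the bad intervals cover more than $q/2$ points. By Vitali's covering lemma there are then disjoint bad intervals of total length at least $q/6$. Disjoint intervals are bad independently, and $J$ contains at most $3^{\#J}$ families of disjoint intervals. Thus

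$$\mathbf E\gamma^{\#\mathcal G}\le\gamma^{q/2}+3^{q+1}\gamma^{q/6}.$$

It follows that $\mathbf E|Q_J|\le(C\gamma^{1/12})^q$ with an absolute constant $C$. □

LEMMA A.2. *There are functions $\psi_t$, holomorphic on $\{|z|<1\}$, real for real $z$ and bounded by $1$, with $\psi_t(0)=0$ and $\nabla\psi_t(0)=0$, such that $\Psi_A=\sum_{t\in A}\psi_t$ has the following properties.*

(i) *$|\nabla^2\Psi_A(0)-\Gamma_A|\le C$ for every interval $A$.*

(ii) *Let $B,B'$ be adjacent intervals of even length $m$, with $B$ on the left, and let $\zeta$ be the last $m/2$ innovations of $B'$. For real $\omega$ with $|\omega|<1$,*

$$\mathbf E\big|\mathbf E(e^{i\omega\cdot H_{B\cup B'}}|\zeta)-e^{\Psi_B(i\omega)}\mathbf E(e^{i\omega\cdot H_{B'}}|\zeta)\big|\le C2^{-m/2}.$$

PROOF. Let $M_{a,b}=\mathbf E\exp(z\cdot H_{[a,b]})$, with $M_{b+1,b}=1$. By (A.4) and independence, $M_{a,b}=\sum_{j=a}^b\mathbf E(Q_{[a,j]})M_{j+1,b}$. The ratios $R_{a,b}=M_{a,b}/M_{a+1,b}$ therefore satisfy

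$$R_{a,b}=\mathbf EQ_{[a,a]}+\sum_{k=1}^{b-a}\mathbf E(Q_{[a,a+k]})\prod_{s=a+1}^{a+k}R_{s,b}^{-1}.$$

Downward induction on $a$, using Lemma A.1, shows that they are well defined and that $|R_{a,b}-1|\le1/2$. For $b'>b$, a second downward induction gives $|R_{a,b}-R_{a,b'}|\le2^{a-b}$, because

$$|R_{a,b}-R_{a,b'}|\le\sum_{k=1}^{b-a}\frac{2^{k+1}}{100^k}\sum_{s=a+1}^{a+k}2^{s-b}+\sum_{k>b-a}50^{-k}\le2^{a-b}.$$

Hence $\psi_a=\lim_{b\to\infty}\log R_{a,b}$ exists uniformly in $z$, with the principal logarithm, and

$$|\log R_{a,b}-\psi_a|\le2^{a-b+1}.\tag{A.5}$$

The stated properties of $\psi_a$ are inherited from $\log R_{a,b}$.

For $A=[a,b]$, (A.5) gives $|\log M_{a,b}-\Psi_A|\le4$. By Cauchy's estimates, $|\nabla^2\Psi_A(0)-\operatorname{cov}(H_A)|\le C$. Also $\operatorname{cov}(S_A)-\operatorname{cov}(H_A)=\operatorname{cov}(S_A-H_A)$, which is bounded by (A.2). This proves (i).

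For (ii), let $z=i\omega$, $B=[a,a'-1]$, $B'=[a',b]$ and $u=a'+m/2$, so that $\zeta=\varepsilon_{[u,b]}$. Classify the partitions in (A.4) by the piece $[j,k]$ that contains $u$. For $s\in\{a,a'\}$ this gives

$$\mathbf E(e^{z\cdot H_{[s,b]}}|\zeta)=\sum_{j=s}^uM_{s,j-1}\mathbf E(L_j|\zeta),\qquad L_j=\sum_{k=u}^bQ_{[j,k]}e^{z\cdot H_{[k+1,b]}}.$$

Since $z$ is imaginary, $|M_{s,j-1}|\le1$ and $\mathbf E|L_j|\le2\cdot100^{j-u}$. For $j\ge a'$ we have $M_{a,j-1}=M_{a',j-1}\prod_{t\in B}R_{t,j-1}$, so (A.5) yields

$$|M_{a,j-1}-e^{\Psi_B}M_{a',j-1}|\le C2^{a'-j}.$$

The expectation in (ii) is thus at most $C\sum_{j\le u}2^{a'-j}100^{j-u}\le C2^{a'-u}$. □

**A.3. Smooth densities.** The function $\Psi_A$ need not be a cumulant generating function. The next lemma shows that it is one up to an exponentially small error.

LEMMA A.3. *Fix $\kappa\in(0,1/8]$. There are $\delta,\ell_1>0$ such that, for every interval $A$ with $\ell=\#A\ge\ell_1$, there is a probability density*

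$$p_A(y)\propto\exp\{-\tfrac12y'\Gamma_A^{-1}y+D_A(y)\},$$

*with $D_A$ smooth and compactly supported, satisfying:*

(i) *$|D_A(y)|\le\kappa(1+y'\Gamma_A^{-1}y)$ and $|\nabla D_A(y)|\le C\ell^{-1}(1+y'\Gamma_A^{-1}y)$;*

(ii) *$|\int e^{i\omega\cdot y}p_A(y)\,dy-e^{\Psi_A(i\omega)}|\le Ce^{-c\ell}$ for $|\omega|\le\delta/2$;*

(iii) *$\int|p_A-p_{A'}*p_{A''}|\le Ce^{-c\ell}$ if $A$ is split into halves $A',A''$ of equal length at least $\ell_1$.*

PROOF. Write $\Psi=\Psi_A$ and $\Gamma=\Gamma_A$. The derivatives of $\Psi$ of any fixed order are $O(\ell)$ on $|z|\le1/2$. By (A.3) and Lemma A.2(i), there are $\delta\le1/4$ and $c_1>0$ such that, for large $\ell$ and real $h,\omega$ of length at most $\delta$,

$$\nabla^2\Psi(h)\ge2c_1\ell\,\mathrm{Id},\qquad\operatorname{Re}\Psi(h+i\omega)\le\Psi(h)-c_1\ell|\omega|^2.\tag{A.6}$$

Let $\chi$ be smooth and even, with $0\le\chi\le1$, equal to $1$ on the ball of radius $1/2$ and supported in the unit ball. Put $\chi_\delta=\chi(\cdot/\delta)$, $F(z)=e^{\Psi(z)-z\cdot y}$ and

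$$q(y)=q_A(y)=(2\pi)^{-d}\int\chi_\delta(\omega)F(i\omega)\,d\omega.$$

This is a real Schwartz function with integral $1$.

Suppose $h$ is real, $|h|\le\delta$ and $F(h)\le1$. By convexity, $F(sh)\le1$ for $0\le s\le1$. The Cauchy–Riemann equations and integration by parts give

$$\frac d{ds}\int\chi_\delta(\omega)F(sh+i\omega)\,d\omega=i\int h\cdot\nabla\chi_\delta(\omega)\,F(sh+i\omega)\,d\omega.$$

By (A.6), the right side is $O(e^{-c_2\ell})$ with $c_2=c_1\delta^2/4$. Hence

$$q(y)=(2\pi)^{-d}\int\chi_\delta(\omega)F(h+i\omega)\,d\omega+O(e^{-c_2\ell}).\tag{A.7}$$

The same formula holds for $\nabla q(y)$, with an extra factor $-(h+i\omega)$ in the integral.

*The central region.* Let $|y|\le a_0\ell$, where $a_0$ is a small constant. By (A.6), the minimizer $h$ of $F$ over the real ball of radius $\delta$ is interior, so $\nabla\Psi(h)=y$. Moreover, $|h|\le C|y|/\ell$ and $e^{-c_2\ell/2}\le F(h)\le1$. Taylor's formula and Lemma A.2(i) give

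$$h=\Gamma^{-1}y+O(\ell^{-1}+\ell^{-2}|y|^2).$$

Using (A.6) and Taylor's formula at $h$, we also have

$$\big|F(h+i\omega)/F(h)-e^{-\omega'\nabla^2\Psi(h)\omega/2}\big|\le C\ell|\omega|^3e^{-c_1\ell|\omega|^2}\qquad(|\omega|\le\delta).$$

The integral in (A.7) therefore equals $F(h)(2\pi)^{d/2}\{\det\nabla^2\Psi(h)\}^{-1/2}\{1+O(\ell^{-1/2})\}$. With an extra factor $\omega$ it is $O(F(h)\ell^{-d/2-1})$, since the Gaussian part then vanishes by symmetry. So for large $\ell$ we have $q(y)>0$ and $\nabla\log q(y)=-h+O(\ell^{-1})$.

It follows that $\tilde D(y)=\log\{q(y)/q(0)\}+\frac12y'\Gamma^{-1}y$ satisfies

$$|\nabla\tilde D(y)|\le C(\ell^{-1}+\ell^{-2}|y|^2),\qquad|\tilde D(y)|\le C\ell^{-1}|y|(1+\ell^{-1}|y|^2).$$

Set $D_A(y)=\chi(y/(2a\ell))\tilde D(y)$, where $a\le a_0/2$ is a constant. If $a$ is small enough in terms of $\kappa$, then (i) holds.

*The tails.* For $|y|\ge a\ell$, take $h=\eta y/|y|$ in (A.7), with $\eta$ a small constant. Then $F(h)\le\exp(C\eta^2\ell-\eta a\ell)\le e^{-c\ell}$, so $|q(y)|\le Ce^{-c\ell}$. Integration by parts in the definition of $q$ also gives $|q(y)|\le C(\ell/|y|)^{d+2}$. A weighted geometric mean of these two bounds shows that $\int_{|y|\ge a\ell}|q|\le Ce^{-c\ell}$.

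The function $q(0)\exp\{-\frac12y'\Gamma^{-1}y+D_A(y)\}$ equals $q$ on $|y|\le a\ell$. By (i), its mass outside that ball is at most $Ce^{-c\ell}$. Normalizing it defines $p_A$, and

$$\int|p_A-q_A|\le Ce^{-c\ell}.\tag{A.8}$$

This gives (ii). Since $\Psi_A=\Psi_{A'}+\Psi_{A''}$, the Fourier transform of $q_A-q_{A'}*q_{A''}$ is $\chi_\delta(1-\chi_\delta)e^{\Psi_A(i\omega)}$. By (A.6), this compactly supported function and its derivatives up to order $d+1$ are $O(e^{-c\ell})$. So $\int|q_A-q_{A'}*q_{A''}|\le Ce^{-c\ell}$, and (iii) follows from (A.8). □

The value of $\kappa$ is fixed in Section A.5 and depends only on $c_0$ and $C_0$.

**A.4. Removing the dependence.** Let $m\ge\ell_1$ be even, and recall that $B_b=\{(b-1)m+1,\ldots,bm\}$.

PROPOSITION A.1. *For $r\ge1$ there are independent $Z_1,\ldots,Z_r$, with $Z_b$ having density $p_{B_b}$, such that*

$$\mathbf P\Big(\max_{k\le r}\Big|S_{km}-\sum_{b\le k}Z_b\Big|>Cm\Big)\le Cre^{-cm}.$$

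*They are functions of $\varepsilon_1,\ldots,\varepsilon_{rm}$ and an independent uniform variable.*

PROOF. Let $\zeta_b$ be the last $m/2$ innovations of $B_b$. For $b\ge2$ let $Y_b=\mathbf E(S_{B_b}|\zeta_{b-1},\varepsilon_{B_b})$. By (A.2),

$$\|S_{B_b}-Y_b\|+\|H_{B_{b-1}}+Y_b-H_{B_{b-1}\cup B_b}\|\le Ce^{-cm}.\tag{A.9}$$

Let $N\sim N(0,m\,\mathrm{Id})$ and $Z\sim p_{B_{b-1}}$ be independent of each other and of the innovations. We claim that

$$d_{\rm TV}\big\{(\zeta_b,\,H_{B_{b-1}}+Y_b+N),\ (\zeta_b,\,H_{B_b}+Z+N)\big\}\le Ce^{-cm}.\tag{A.10}$$

Let $\varphi_1,\varphi_2$ be the conditional characteristic functions of $H_{B_{b-1}}+Y_b$ and $H_{B_b}+Z$ given $\zeta_b$. By (A.9), Lemma A.2(ii) and Lemma A.3(ii), we have $\mathbf E|\varphi_1(\omega)-\varphi_2(\omega)|\le Ce^{-cm}$ for $|\omega|\le\delta/2$. Let $g_1,g_2$ be the conditional densities after adding $N$. Fourier inversion gives

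$$\mathbf E\sup_y|g_1(y)-g_2(y)|\le\int\mathbf E|\varphi_1(\omega)-\varphi_2(\omega)|\,e^{-m|\omega|^2/2}\,d\omega\le Ce^{-cm}.$$

For $|\omega|>\delta/2$ we used only the Gaussian factor. By (A.2) and Lemma A.3(i), each of $H_{B_b}$, $Y_b$, $Z$ and $N$ has length at most $Cm$, except with probability $Ce^{-m}$. Integrating $|g_1-g_2|$ over a ball of radius $Cm$ proves (A.10).

Let $\nu_b$ be the law of $(\zeta_b,H_{B_b}+N)$. We construct $V_b$ and $Z_{b-1}$ recursively, so that:

(a) $(\zeta_b,V_b)$ has law $\nu_b$, and $Z_j$ has density $p_{B_j}$ for $j<b$;

(b) $Z_1,\ldots,Z_{b-1}$ and the pair $(\zeta_b,V_b)$ are mutually independent;

(c) all of these are functions of $\varepsilon_1,\ldots,\varepsilon_{bm}$ and auxiliary variables.

Start with $V_1=H_{B_1}+N$. Suppose step $b-1$ is complete, and put $T_b=V_{b-1}+Y_b$. The vector $Y_b$ depends only on $\zeta_{b-1}$ and the new innovations $\varepsilon_{B_b}$. Hence $(\zeta_b,T_b)$ has the first law in (A.10) and is independent of $(Z_1,\ldots,Z_{b-2})$.

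Given $\zeta_b$, couple $T_b$ maximally with a vector $T_b'$ such that $(\zeta_b,T_b')$ has the second law in (A.10). Then split $T_b'=V_b+Z_{b-1}$ by conditional sampling, so that $((\zeta_b,V_b),Z_{b-1})$ has law exactly $\nu_b\otimes p_{B_{b-1}}$. These operations use only $(\zeta_b,T_b)$ and new auxiliary variables. So (a)–(c) hold at step $b$, and

$$\mathbf P(V_{b-1}+Y_b\ne Z_{b-1}+V_b)\le Ce^{-cm}.$$

After step $r$, draw $Z_r$ independently. Outside an event of probability $Cre^{-cm}$, we have for all $k\le r$

$$S_{km}-\sum_{b\le k}Z_b=S_{B_1}-V_1+V_k-Z_k+\sum_{b=2}^k(S_{B_b}-Y_b).$$

The first four terms are controlled by the tail bounds above and a union bound. The last sum is controlled by (A.9) and Markov's inequality. □

**A.5. The dyadic scheme.**

LEMMA A.4. *Let $\Delta$ have density proportional to $\exp\{-\frac12y'\Theta^{-1}y+F(y)\}$, where $\Theta$ is positive definite and $F$ is smooth with compact support. Then $\Delta$ can be coupled with $\Delta^*\sim N(0,\Theta)$ so that, for all $t>0$,*

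$$\mathbf Ee^{t|\Delta-\Delta^*|}\le\mathbf Ee^{t|\Theta\nabla F(\Delta)|}.$$

PROOF. The law of $\Delta$ is invariant for the diffusion

$$d\Delta_s=\{-\Delta_s+\Theta\nabla F(\Delta_s)\}\,ds+(2\Theta)^{1/2}dW_s,$$

whose drift is Lipschitz. Its stationary version satisfies

$$\Delta_0=\int_{-\infty}^0e^s\,\Theta\nabla F(\Delta_s)\,ds+\int_{-\infty}^0e^s(2\Theta)^{1/2}dW_s.$$

The last integral has law $N(0,\Theta)$. Call it $\Delta^*$, and apply Jensen's inequality to the first integral. □

The joint law so obtained is a functional of the stationary diffusion. In particular, it depends measurably on the parameter in $F$ below.

PROPOSITION A.2. *Independent $Z_b\sim p_{B_b}$, $b\le r$, can be coupled with independent $\xi_{B_b}\sim N(0,\Gamma_{B_b})$ so that, for all $y>0$,*

$$\mathbf P\Big(\max_{k\le r}\Big|\sum_{b\le k}(Z_b-\xi_{B_b})\Big|>y\Big)\le Cre^{-cm}+Cr^Ce^{-cy}.$$

PROOF. By adding blocks we may take $r=2^J$. Form the binary tree whose root is $A_0=B_1\cup\cdots\cup B_r$ and whose leaves are the blocks. The children $A',A''$ of a node $A$ are its two halves.

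*Construction.* At the root, couple $Z_{A_0}\sim p_{A_0}$ with $\xi_{A_0}\sim N(0,\Gamma_{A_0})$ by Lemma A.4. Given $Z_A$, draw $Z_{A'}$ from the density proportional to $v\mapsto p_{A'}(v)p_{A''}(Z_A-v)$, and put $Z_{A''}=Z_A-Z_{A'}$. Define

$$\Delta_A=Z_{A'}-\Gamma_{A'}\Gamma_A^{-1}Z_A,\qquad\Theta_A=(\Gamma_{A'}^{-1}+\Gamma_{A''}^{-1})^{-1}.$$

Conditionally on $Z_A$, the density of $\Delta_A$ has the form in Lemma A.4, with $\Theta=\Theta_A$ and $F=D_{A'}(Z_{A'})+D_{A''}(Z_{A''})$. Draw $\Delta_A$ jointly with $\Delta_A^*\sim N(0,\Theta_A)$ as in that lemma, using new randomness at each node. Put

$$\xi_{A'}=\Gamma_{A'}\Gamma_A^{-1}\xi_A+\Delta_A^*,\qquad\xi_{A''}=\xi_A-\xi_{A'}.$$

The conditional law of $\Delta_A^*$ given everything drawn earlier is $N(0,\Theta_A)$. So the $\xi_{B_b}$ are independent with the required laws.

If $Z_A$ had density $p_{A'}*p_{A''}$, its children would be independent with densities $p_{A'}$ and $p_{A''}$. By Lemma A.3(iii) and induction on the level, the law of the leaves $(Z_{B_b})$ is within $Cre^{-cm}$ of $\bigotimes_bp_{B_b}$ in total variation. A maximal coupling corrects this law, at the cost of the first term in the proposition.

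*The error along a path.* Let $e_A=\Delta_A-\Delta_A^*$ and $e_0=Z_{A_0}-\xi_{A_0}$. Fix $k\le r$ and let $P=[1,km]$. Telescoping over the levels gives

$$\sum_{b\le k}(Z_{B_b}-\xi_{B_b})=\Gamma_P\Gamma_{A_0}^{-1}e_0+\sum_A\big(\Gamma_{A'\cap P}\Gamma_{A'}^{-1}-\Gamma_{A''\cap P}\Gamma_{A''}^{-1}\big)e_A.\tag{A.11}$$

The coefficients are bounded, by (A.3). They vanish unless $A$ is an ancestor of $B_k$.

Put $u_A=Z_A'\Gamma_A^{-1}Z_A$ and $w_A=\Delta_A'\Theta_A^{-1}\Delta_A$. Then $u_{A'}+u_{A''}=u_A+w_A$. By (A.3), $|\Gamma_{A'}^{1/2}\Gamma_A^{-1/2}|^2\le C_0/(C_0+c_0)<1$, and likewise for $A''$. Hence there are $\beta<1$ and $C_1\ge1$, depending only on $c_0$ and $C_0$, such that

$$\max(u_{A'},u_{A''})\le\beta u_A+C_1w_A.\tag{A.12}$$

We now fix $\kappa=(1-\beta)/(16C_1)$. Lemma A.3(i) gives

$$|F|\le\kappa(2+u_A+w_A),\qquad|\Theta_A\nabla F|\le C_2(1+u_A+w_A).$$

Let $\mathbf E_A$ denote expectation given the earlier levels. The first bound gives $\mathbf E_Ae^{w_A/4}\le Ce^{2\kappa u_A}$. By Jensen's inequality,

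$$\mathbf E_Ae^{\tau w_A}\le Ce^{8\kappa\tau u_A},\qquad0<\tau\le1/4.\tag{A.13}$$

Let $s=1/(8C_1)$ and $t=s(1-\beta)/(4C_2)$. For either child $\tilde A$ of $A$, Lemma A.4, (A.12) and (A.13) yield

$$\mathbf E_Ae^{2t|e_A|}\le Ce^{4tC_2u_A},\qquad\mathbf E_Ae^{2su_{\tilde A}}\le Ce^{2s(\beta+8\kappa C_1)u_A}.$$

Since $2tC_2+s(\beta+8\kappa C_1)=s$, the Cauchy–Schwarz inequality gives

$$\mathbf E_A\exp(t|e_A|+su_{\tilde A})\le C\exp(su_A).$$

At the root, the same estimates give $\mathbf E\exp(t|e_0|+su_{A_0})\le C$, after enlarging $C_2$ if necessary. Iterating along the ancestors of $B_k$, we obtain

$$\mathbf E\exp\Big(t|e_0|+t\sum_{A\supsetneq B_k}|e_A|\Big)\le C^{J+1}.$$

The proposition follows from (A.11), Markov's inequality and a union bound over $k$. □

**A.6. Proof of Theorem 3.1.** Let $m=2\lceil K_0x\rceil$ and $r=\lfloor n/m\rfloor$. If $r=0$, then (A.1) is empty. Otherwise, construct $(Z_b)$ by Proposition A.1. Then construct $(\xi_{B_b})$ from $(Z_b)$ and a new uniform variable, with the joint law in Proposition A.2. Since $r\le e^x$ and $x\ge1$, we obtain (A.1) by taking first $K_0$ and then $K$ large. This proves (i).

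For (ii), let $n_0=0$ and $n_j=2^{2^j}$ for $j\ge1$. Conditions (A1)–(A3) are invariant under time shifts. Apply (i) on each interval $(n_{j-1},n_j]$, with $x=\log n_j$ and independent uniform variables. The Gaussian vectors of different intervals depend on disjoint sets of innovations, so they are independent. By the Borel–Cantelli lemma, the error on the $j$th interval is at most $K\log n_j$ for all large $j$. For $n_{j-1}<n\le n_j$ and $j\ge2$,

$$\sum_{l\le j}\log n_l\le2\log n_j\le4\log n.$$

This proves (ii). □

**A.7. Proof of Theorem 2.1.** Assume (i). Form a vector from $X_t\cos t\lambda_j$ and $X_t\sin t\lambda_j$, $j\le p$, omitting the sine when $\lambda_j\in\{0,\pi\}$. It satisfies (A1). It satisfies (A2) by stationarity and Hölder's inequality.

For an interval $A$, let $S_A(\lambda)=\sum_{t\in A}X_te^{it\lambda}$. Then

$$\mathbf E\{S_A(\lambda)\overline{S_A(\mu)}\}=\sum_kr(k)e^{ik\lambda}\sum_{t\in A\cap(A-k)}e^{it(\lambda-\mu)}.$$

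This is $2\pi f(\lambda)\#A+O(1)$ if $\lambda\equiv\mu\pmod{2\pi}$, and $O(1)$ otherwise. Taking $\lambda,\mu\in\{\pm\lambda_j\}$ shows that (A3) holds with a constant diagonal matrix $\Sigma_t$. Its entries are $\pi f(\lambda_j)$, twice, for interior frequencies, and $2\pi f(\lambda_j)$ at $0$ and $\pi$. Theorem 3.1(ii), with Brownian interpolation between integer times, gives (ii). Clearly (ii) implies (iii).

Assume (iii), and fix $\lambda=\lambda_j$. Brownian increments over windows of length at most $\log n$ in $[0,n]$ are uniformly $O_{\mathbf P}(\log n)$. So there is $K$ such that, for all large $n$ and all $\ell\le\log n$,

$$\mathbf P\Big(\max_{0\le k\le n-\ell}|S_{k+\ell}(\lambda)-S_k(\lambda)|\le K\log n\Big)\ge1/2.$$

Let $L=\lceil K_1\log n\rceil$, and consider $k=a(L+\ell)$ for $0\le a<\lceil\sqrt n\rceil$. Replace each increment by its conditional expectation given $\varepsilon_{k-L+1},\ldots,\varepsilon_{k+\ell}$. The moduli of the new variables are i.i.d. If $K_1$ is large, then by (2.1) each replacement changes the increment by more than $1$ with probability at most $n^{-2}$.

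Let $\pi_n$ be the probability that one of the new moduli exceeds $K\log n+1$. Then $(1-\pi_n)^{\sqrt n}\ge1/2-1/n\ge e^{-1}$, so $\pi_n\le n^{-1/2}$. Therefore

$$\mathbf P(|S_\ell(\lambda)|>K\log n+2)\le2n^{-1/2}$$

for all $\ell\ge1$ and all $n\ge\max(e^\ell,n_*)$, where $n_*$ does not depend on $\ell$. Integrating this tail bound gives (2.2) with $c=1/(4K)$. □

**A.8. Proof of Corollary 2.2.** Let $R=\lfloor1/b_n\rfloor$. Split $[1,n]$ into $O(nb_n)$ intervals $A$ of length $R$, the last possibly shorter. On each, apply Theorem 3.1(i) to $X_te^{it\lambda}$, with $x=10\log n$ and its own uniform variable. This gives i.i.d. complex normal $\xi_1,\ldots,\xi_n$ with $\mathbf E|\xi_t|^2=2\pi f(\lambda)$.

Let $\tilde X_t=\mathbf E(X_t|\varepsilon_{t-R},\ldots,\varepsilon_t)$. Then $\sum_{t\le n}\|X_t-\tilde X_t\|\le Cn\rho^R$, which is smaller than any power of $1/n$. For $|\omega|\le b_n$, put

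$$F_A(\omega)=\sum_{t\in A}e^{it\omega}(\tilde X_te^{it\lambda}-\xi_t).$$

These variables are centered and form a 1-dependent sequence. Summation by parts gives $|F_A(\omega)|\le C\log n$, except with probability $2n^{-10}$. Since $\|F_A(\omega)\|\le Cn$, truncation at this level changes the mean by $O(n^{-4})$.

Apply Hoeffding's inequality to the odd and even intervals separately, and take a union bound over $\omega=\theta_j-\lambda$. This gives

$$\max_{|\theta_j-\lambda|\le b_n}n^{-1/2}\Big|S_n(\theta_j)-\sum_{t=1}^n\xi_te^{it(\theta_j-\lambda)}\Big|=O_{\mathbf P}(\sqrt{b_n}\log^{3/2}n).$$

By orthogonality, the variables $E_j=|\sum_t\xi_te^{it(\theta_j-\lambda)}|^2/\{2\pi nf(\lambda)\}$ are i.i.d. standard exponential, and their maximum is $O_{\mathbf P}(\log n)$. Squaring and using $f(\theta_j)=f(\lambda)+O(b_n)$ completes the proof. □

## REFERENCES

[1] Andrews, D. W. K. (1984). Nonstrong mixing autoregressive processes. *J. Appl. Probab.* **21** 930–934.

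[2] Bártfai, P. (1966). Die Bestimmung der zu einem wiederkehrenden Prozess gehörenden Verteilungsfunktion aus den mit Fehlern behafteten Daten einer einzigen Realisation. *Studia Sci. Math. Hungar.* **1** 161–168.

[3] Berkes, I., Liu, W. and Wu, W. B. (2014). Komlós–Major–Tusnády approximation under dependence. *Ann. Probab.* **42** 794–817.

[4] Bougerol, P. and Lacroix, J. (1985). *Products of Random Matrices with Applications to Schrödinger Operators.* Birkhäuser, Boston.

[5] Cuny, C., Dedecker, J., Korepanov, A. and Merlevède, F. (2020). Rates in almost sure invariance principle for quickly mixing dynamical systems. *Stoch. Dyn.* **20** 2050002.

[6] Cuny, C., Dedecker, J. and Merlevède, F. (2024). Strong approximations for a class of dependent random variables with semi-exponential tails. *J. Theoret. Probab.* **37**.

[7] Cuny, C., Merlevède, F. and Peligrad, M. (2013). Law of the iterated logarithm for the periodogram. *Stochastic Process. Appl.* **123** 4065–4089.

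[8] Einmahl, U. (1989). Extensions of results of Komlós, Major, and Tusnády to the multivariate case. *J. Multivariate Anal.* **28** 20–68.

[9] Gouëzel, S. (2010). Almost sure invariance principle for dynamical systems by spectral methods. *Ann. Probab.* **38** 1639–1671.

[10] Gruber, C. and Kunz, H. (1971). General properties of polymer systems. *Comm. Math. Phys.* **22** 133–161.

[11] Heinrich, L. (1982). A method for the derivation of limit theorems for sums of $m$-dependent random variables. *Z. Wahrsch. Verw. Gebiete* **60** 501–515.

[12] Kallenberg, O. (2002). *Foundations of Modern Probability*, 2nd ed. Springer, New York.

[13] Karmakar, S. and Wu, W. B. (2020). Optimal Gaussian approximation for multiple time series. *Statist. Sinica* **30** 1399–1417.

[14] Komlós, J., Major, P. and Tusnády, G. (1975, 1976). An approximation of partial sums of independent RV's and the sample DF. I, II. *Z. Wahrsch. Verw. Gebiete* **32** 111–131; **34** 33–58.

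[15] Lin, Z. and Liu, W. (2009). On maxima of periodograms of stationary processes. *Ann. Statist.* **37** 2676–2695.

[16] Liu, W. and Wu, W. B. (2010). Asymptotics of spectral density estimates. *Econometric Theory* **26** 1218–1245.

[17] Merlevède, F. and Rio, E. (2015). Strong approximation for additive functionals of geometrically ergodic Markov chains. *Electron. J. Probab.* **20** no. 14.

[18] Peligrad, M. and Wu, W. B. (2010). Central limit theorem for Fourier transforms of stationary processes. *Ann. Probab.* **38** 2009–2022.

[19] Sakhanenko, A. I. (1984). Rate of convergence in the invariance principle for variables with exponential moments that are not identically distributed. *Trudy Inst. Mat. (Novosibirsk)* **3** 4–49.

[20] Shao, X. and Wu, W. B. (2007). Asymptotic spectral theory for nonlinear time series. *Ann. Statist.* **35** 1773–1801.

[21] Wu, W. B. (2007). Strong invariance principles for dependent random variables. *Ann. Probab.* **35** 2294–2320.

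[22] Wu, W. B. and Shao, X. (2004). Limit theorems for iterated random functions. *J. Appl. Probab.* **41** 425–436.

[23] Zaitsev, A. Yu. (1998). Multidimensional version of the results of Komlós, Major and Tusnády for vectors with finite exponential moments. *ESAIM Probab. Statist.* **2** 41–108.
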